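# Parallel Sampling with Exact Scores Needs Nearly √n Rounds

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider sampling from an $n$-dimensional distribution that is accessible only through its score function, as in a diffusion model. Anari et al. showed that $\tilde O(\sqrt n)$ rounds of parallel queries suffice. The known lower bounds in this setting have order $n^{1/3}$ and assume either inexact scores or a weaker oracle. In this paper, we prove that a sampler making $T$ queries to the *exact* score needs $\Omega(\sqrt n/\log^2(nT))$ rounds, which determines the round complexity up to logarithmic factors. The bound holds on the binary cube, even if the oracle returns the exact expectation of any product function. Our hard instance hides a clique in a random graph. To keep exact answers from leaking the clique, we use a source of noise that is built into the target.

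## I. Introduction

Parallel sampling is a query problem between a sampler and an oracle that holds an unknown distribution $\mu$ in $n$ dimensions [1], [2]. In each round, the sampler submits a batch of queries and receives all of the answers. It must eventually output a sample whose law is close to $\mu$. We ask how many rounds this takes when the number of queries is polynomial.

The oracle of greatest practical interest is the *score*, or equivalently the Gaussian denoiser, which diffusion models are trained to compute. Anari et al. [2] showed that $\tilde O(\sqrt n)$ rounds of score queries suffice to sample a slightly smoothed version of any target of polynomial radius. Anari, Gao and Rubinstein [1] proved a lower bound of $\tilde\Omega(n^{1/3})$ for a weaker oracle, which can only pin coordinates. Kou and Wang [3] obtained the same exponent for approximate scores, and a linear bound for approximate scores of unsmoothed anisotropic boxes. The exponent $1/3$ comes from a trade-off that goes back to Karp, Upfal and Wigderson [4].

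It was therefore open whether exact scores allow far fewer than $\sqrt n$ rounds. They give polylogarithmic samplers for several natural families [5]. Moreover, linear combinations of exact answers can cancel the bulk of a distribution and expose its fine structure.

*Contributions.* We show that the exponent $1/2$ is optimal.

- We prove that $\Omega(\sqrt n/\log^2(nT))$ rounds are necessary to sample from a distribution on $\{\pm1\}^n$ given $T$ exact expectations of product functions.
- We build noise into the target, and analyze it by a slicing that resembles that of Flamich and Theis [6]. No linear combination of queries cancels this noise, even after earlier rounds have exposed part of it.
- We deduce that the round complexity of sampling with exact scores, and with exact weighted counts, is $\tilde\Theta(\sqrt n)$.

## II. Background

*Notation:* We write $[a:b]$ for the integers from $a$ to $b$, and $[n]=[1:n]$. The Euclidean norm is $|\cdot|_2$, the $L^q$ norm of a random variable is $\|\cdot\|_q$, and total variation distance is $d_{TV}$. For operators on functions, $A\le B$ means that $Af\le Bf$ for all $f\ge0$.

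*Product queries:* A product query is a function $f(x)=\prod_{j}f_j(x_j)$ on $\{\pm1\}^n$ with arbitrary real factors. Its answer is the real number $\mu(f)=\mathbb E_{X\sim\mu}[f(X)]$. Samplers may be randomized, and their computation is unrestricted.

*Greedy rejection sampling:* The sampler of Harsha et al. [7] cuts a density ratio $r$ into horizontal slices and assigns the $k$th slice to the $k$th proposal. Flamich and Theis [6] formulate it through the superlevel sets of $r$. They also confine later proposals to nested sets and rescale accordingly.

A similar correspondence between index and height appears in our proof. If the $k$th proposal has weight proportional to $1/k$, then for *every* $r$ in a large class, some single proposal carries a sizeable part of $\mathbb E[r]$. Related weightings appear in the Poisson functional representation [8], precision sampling [9] and $\ell_1$ subspace embeddings [10].

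*Standard tools:* We use three known facts.

1. (Auerbach's lemma) A finite-dimensional normed space has a basis of unit vectors in which every coefficient of a vector $h$ has absolute value at most $\|h\|$.
2. ([11]) For a class of VC dimension $d$, an i.i.d. sample of size at least $\max\{\frac4\epsilon\log_2\frac2\delta,\frac{8d}\epsilon\log_2\frac{13}\epsilon\}$ meets every member of measure greater than $\epsilon$, with probability at least $1-\delta$.
3. ([12]) If membership of each point is decided by the sign of a polynomial of degree at most $2n$ in $k$ real parameters, the class has VC dimension $O(k\log n)$.

## III. A Lower Bound for Product Queries

In this section, we construct a distribution whose samples spell out a large clique in a sparse random graph. We show that a round of queries enlarges the cliques known to the sampler by only $O(\log(nT))$ vertices. Clique search with ordinary edge queries was studied in [13]. Our queries aggregate exponentially many edges at once, and require a different argument.

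**Theorem III.1.** *There is a constant $c>0$ with the following property. Let $T\ge2$ and $1\le R\le c\sqrt n/\log_2^2(nT)$. There is a random distribution $\mu$ on $\{\pm1\}^n$ such that, for every sampler making fewer than $T$ product queries in $R$ rounds, the output law $\hat\mu$ satisfies*
$$\mathbb E[d_{TV}(\hat\mu,\mu)]\ge1-o(1).$$
*The $o(1)$ term tends to zero as $n\to\infty$, uniformly in $T$, $R$ and the sampler.*

*Parameters:* Let
$$L=1000\lceil\log_2(nT)\rceil,\quad \theta=4L,\quad p=2^{-\theta},\quad K=\Big\lfloor\frac{\sqrt n}{4000L}\Big\rfloor,$$
$$\Lambda=10^6\theta KL,\quad m=3\Lambda,\quad u=\frac{2^{-m}}{\Lambda},\quad \beta=\frac{\theta K}{\Lambda}=\frac{10^{-6}}{L},$$
and let $\gamma=2^{-7}$ and $\sigma=n^{-3}$. We take $n$ large and choose $c$ so that $R<K/(4L)$. In particular, $K>4L$.

Since $Km\le n$, we can form $K$ blocks of $m$ bits and fix the other coordinates to $1$. We thus work on $\Sigma^K$, where $\Sigma=\{\pm1\}^m$.

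Let $P_b$ average a function over block $b$, and put
$$\bar P=\frac1K\sum_bP_b,\qquad \mathcal P=\sum_{a\ge0}\frac{\bar P^a}{(a+1)(a+2)}.$$
These are commuting Markov operators. Comparing coefficients gives
$$1\le2\mathcal P,\qquad \mathcal P\bar P\le3\mathcal P,\qquad \mathcal P^2\le8\mathcal P.\tag{1}$$

*The graph:* A vertex is a triple $v=(b,\ell,\alpha)$ with block $b\in[K]$, level $\ell\in[\Lambda+1:2\Lambda]$ and label $\alpha\in\Sigma$. It has weight $w_v=2^{-\ell}/\Lambda$ and is *present* with probability $2^{\ell-m}$. The product of these two numbers is $u$. Two vertices in different blocks are joined with probability $p$.

Throughout, sets of vertices have at most one member per block. A *clique* is a set of present, pairwise joined vertices. The operator $\delta_v$ substitutes $\alpha$ into block $b$ of a function's argument. We write $\delta_S=\prod_{v\in S}\delta_v$ and $P_v=P_b$.

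*The proposals:* For $i\in[0:K^2]$, generation $i$ consists of $J_i=2^{in^3}$ proposals. We write $|z|$ for the generation of a proposal $z$. The $k$th proposal of generation $i$ has share and weight
$$\omega_z=\frac{1/k}{\sum_{k'\le J_i}1/k'}\ge\frac1{kn^4},\qquad w_z=\gamma^i\omega_z.$$
The single proposal of generation $0$ is the root. It is on, and it carries the string $(1,\dots,1)$. Every other proposal $z$

- is *on* with probability $1/2$;
- picks a parent in the previous generation according to the shares;
- draws an increment from $\mathcal P((1,\dots,1),\cdot)$ and multiplies its parent's string by it, coordinatewise, to get $x_z$;
- is joined to each vertex with probability $p$.

All of these choices are independent. Note that $x_z\sim\mathcal P(x_{\mathrm{parent}},\cdot)$.

The *lineage* of $z$ consists of $z$ and its ancestors, without the root. A pair $(z,S)$ is a *state* if the whole lineage is on, and $S$ is a clique joined to every member of the lineage. Thus, each generation restricts its parent's vertex set to a random subset.

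*The target:* Define
$$W_z(S)=p^{-|z||S|-\binom{|S|}2}\prod_{v\in S}w_v,\qquad Z_z(h)=\sum_{Q:\,(z,Q)\text{ state}}W_z(Q)\,\delta_Qh(x_z).$$
With independent standard Gaussians $g_z$, let
$$\nu=\sum_zw_z(1+\sigma g_z)Z_z,\qquad \mu=\nu/\nu(1).$$
There are at most $2^{n^4}$ proposals, so all factors $1+\sigma g_z$ lie in $[1/2,3/2]$ with probability $1-o(1)$. Otherwise, we let $\mu$ be arbitrary. Let $G$ denote all of the random choices except the $g_z$. Finally, put
$$\mathsf Ah=(w_zZ_z(h))_z,\qquad \|h\|_*=|\mathsf Ah|_2,$$
so that $\nu(h)=\langle\mathbf 1+\sigma g,\mathsf Ah\rangle$.

*Proof of Theorem III.1.* The proof rests on five lemmas. Let $\mathcal E$ be the set of strings that agree with the labels of some clique of size at least $K/4$.

**Lemma III.1.** *With probability $1-o(1)$, we have $\mu(\mathcal E)=1-o(1)$.*

*Proof.* Each block has $1/u$ vertices. Hence, for every $z$,
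$$\mathbb E[Z_z(\mathbf 1_{\mathcal E^c})]\le\sum_{s<K/4}\binom Ks\le2^Ke^{-K/8}.$$
Also, $\mathbb E[Z_{\mathrm{root}}(1)]=2^K$. Lemma A.1, with $q=2$ and $\epsilon=2^{-\Lambda}p^{-K}$, shows that $Z_{\mathrm{root}}(1)\ge2^{K-1}$ with probability $1-o(1)$. Since $\sum_zw_z\le2$, Markov's inequality gives the claim. ∎

Next, we decompose the answers to a fixed list of at most $T$ product functions that includes the constant $1$. Let $V$ be their span.

Let $\mathcal F_b$ be the span of their factors on block $b$, with the $L^1$ norm of the uniform measure. Let $\kappa_b$ be the sum of the absolute values of an Auerbach basis of $\mathcal F_b$. For $v=(b,\ell,\alpha)$, put $\kappa_v=\kappa_b(\alpha)$. Then
$$\kappa_v\ge1,\qquad \sum_vu\kappa_v\le KT,\qquad \delta_v|f|\le\kappa_vP_b|f|\quad(f\in\mathcal F_b).$$
Define the *height* $y_v=L+\log_2(w_v\kappa_v)$ and
$$F_z(S)=\log_2\Big(W_z(S)\prod_{v\in S}2^L\kappa_v\Big)=\sum_{v\in S}(y_v+\theta|z|)+\theta\binom{|S|}2.$$

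A state $(z,S)$ is a *core* if $F_z(S)\ge F_z(S')$ for all $S'\subseteq S$. A set $U$ is *light over* $S$ if $F_z(S\cup I)<F_z(S)$ for all nonempty $I\subseteq U$.

Every state $(z,Q)$ contains exactly one core $(z,S)$ with $Q\setminus S$ light over $S$. A largest maximizer of $F_z$ over the subsets of $Q$ is one such core. If $S'\not\subseteq S$ were another, supermodularity would give
$$0>F_z(S\cup S')-F_z(S)\ge F_z(S')-F_z(S\cap S')\ge0,$$
and the case $S\not\subseteq S'$ is symmetric. Consequently,
$$Z_z(h)=\sum_{S:\,(z,S)\text{ core}}\Psi_{z,S}h(x_z),\qquad \Psi_{z,S}=\sum_{U}W_z(S\cup U)\,\delta_{S\cup U},$$
where $U$ ranges over the light sets for which $(z,S\cup U)$ is a state.

We compare $\Psi_{z,S}$ with an operator in which the low vertices are replaced by their mean. For $h\in V$, let
$$B_{b,j}=\sum_{v\text{ in block }b:\ y_v<-\theta j}u\,\delta_v,\qquad h_S^j=\delta_S\prod_{b\text{ not used by }S}(1+B_{b,j})\,h,$$
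$$H_{z,S}=W_z(S)\,h_S^{|z|+|S|},\qquad M_{z,S}(h)=w_z\,\mathcal P|H_{z,S}|(x_z).$$
We call the seminorm $M_{z,S}$ the *mass* of the state, and write $M$ for the total mass of all cores.

We record three estimates. For a fixed block and label, heights are spaced by $1$. Hence, summing over the vertices of block $b$ whose heights lie in a half-open window of integer width $s$,
$$\sum_vu\,\delta_v\le\frac s\Lambda P_b,\qquad \sum_vu\le\frac s\Lambda.\tag{2}$$

For $B=B_{b,j}$ we have $B^2=(B1)B$, and so $(1+B)^{-1}=1-B/(1+B1)$. Since $B\le P_b$, it follows that $|\delta_v(1+B)^{-1}f|\le(\delta_v+P_b)|f|$. By (2), for $j'\ge j$,
$$|(1+B_{b,j'})(1+B)^{-1}f-f|\le\frac{2\theta(j'-j)}\Lambda P_b|f|.$$
Multiplying over the blocks gives
$$|h_{S\cup D}^{j'}|\le e^{2\beta(j'-j)\bar P}\prod_{v\in D}(\delta_v+P_v)|h_S^j|.\tag{3}$$

As a function of block $b$, $h_S^j$ belongs to $\mathcal F_b$. Since $\mathcal PP_b\le3K\mathcal P$, for disjoint $D$ and $I$ we get
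$$\mathcal P\prod_{v\in D\cup I}(\delta_v+P_v)|h_S^j|\le\prod_{v\in I}(6K\kappa_v)\cdot\mathcal P\prod_{v\in D}(\delta_v+P_v)|h_S^j|.\tag{4}$$

Let $\xi_v$ be independent, equal to $1/p$ with probability $p$ and to $0$ otherwise. Write $\xi^U=\prod_{v\in U}\xi_v$. Let $\Psi^\xi_{z,S}$ be $\Psi_{z,S}$ with the term for $U$ multiplied by $\xi^U$.

**Lemma III.2.** *There are linear operators $\bar\Psi_{z,S}$, depending only on the list of product functions, $|z|$ and $S$, with the following property. With probability at least $1-\exp(-2^{L/5})$, for all states $(z,S)$ and all $h\in V$:*

*(a) $|\Psi_{z,S}h-\bar\Psi_{z,S}h|\le2^{-L/5}\,\mathcal P|H_{z,S}|$ and $|\bar\Psi_{z,S}h|\le3\,\mathcal P|H_{z,S}|$;*

*(b) $\mathbb E_\xi|\Psi_{z,S}^\xi h-H_{z,S}|\le\frac1{32}\mathcal P|H_{z,S}|$;*

*(c) for each $s$, at most $2^{3Ls/2}$ cores $(z,S')$ have $S'\supseteq S$ and $|S'\setminus S|=s$.*

The proof is a moment calculation, given in Appendix B. The next lemma is the slicing step. It shows that the noise is comparable to the mass, whatever cancellations $h$ contains.

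**Lemma III.3.** *With probability $1-o(1)$, the following holds simultaneously for all lists that satisfy (b) and (c). For every $h\in V$,*
$$\sum_{\text{cores with }|z|<K^2}M_{z,S}(h)\le\tfrac12Tn^{16}\|h\|_*.$$

*Proof.* We begin with two crude bounds:
$$|Z_z(h)|\le2^{n^2}\|h\|_\infty,\qquad \mathcal P|H_{z,\emptyset}|\ge2^{-2n}\|h\|_\infty.\tag{5}$$
The first holds because there are at most $2^{2n}$ sets $Q$, and each has $W_z(Q)\le p^{-2K^3}$. The second follows from $\bar P^K\ge K^{-K}\prod_bP_b$ and $\|h\|_\infty\le2^K\|H_{z,\emptyset}\|_\infty$.

Fix $i<K^2$, and condition on the graph and on generations $0,\dots,i$. The proposals of generation $i+1$ are then i.i.d. Let $Y_k$ be the value of $|Z_z(h)|$ for the $k$th of them, and let $Y$ denote a generic copy.

**Step 1: the mean of $Y$.** For real numbers $a_S$,
$$\Big|\sum_Sa_S\Big|\ge\sum_S|a_S|-\sum_{S\ne S'}\sqrt{|a_Sa_{S'}|},$$
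where the last sum is over ordered pairs. To see this, keep only the pairs that involve the largest term.

Take $a_S=\xi^Sb_S$, where $(z,S)$ ranges over the cores at a fixed $z$. We have $\mathbb E\sqrt{\xi^S\xi^{S'}}=p^{|S\triangle S'|/2}$. Applying (c) to $S\cap S'$ gives, for each $S$,
$$\sum_{S'\ne S}p^{|S\triangle S'|/2}\le\sum_{(a,s)\ne(0,0)}(K2^{-2L})^a2^{-Ls/2}\le\tfrac12.$$
By the AM–GM inequality, $\mathbb E|\sum_S\xi^Sb_S|\ge\frac12\sum_S|b_S|$.

A child $z'$ of $z$ that is on has $Z_{z'}(h)=\sum_S\xi^S\Psi_{z,S}^\xi h(x_{z'})$, and $\xi^S$ is independent of $\Psi^\xi_{z,S}$. By (b) and (1),
$$\mathbb E|Z_{z'}(h)|\ge\Big(\frac12-\frac8{32}\Big)\sum_S\mathcal P|H_{z,S}|(x_z).$$
Averaging over the parent and over being on,
$$\gamma^i\,\mathbb E[Y]\ge\frac18\sum_{\text{cores with }|z|=i}M_{z,S}(h).\tag{6}$$

**Step 2: slicing $Y$.** For fixed choices of a proposal, $Z_z(h)^2$ is a polynomial of degree $2n$ in the $2nT$ parameters of a sum of $T$ product functions. The superlevel sets $\{Y>s\}$, over all such $h$ and all $s\ge0$, thus have VC dimension $O(Tn\log n)$.

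With probability $1-o(1)$, for every $i$ and every $\ell\le\log_2J_{i+1}$, the first $2^\ell$ proposals therefore meet each superlevel set of measure greater than $Tn^62^{-\ell}$.

Let $Y^*=\max_kY_k/k$. The first $2^\ell$ proposals miss $\{Y>2^\ell Y^*\}$, so this set has measure at most $Tn^62^{-\ell}$. Adding up the slices between the levels $2^\ell Y^*$, and using (5) for the top slice,
$$\mathbb E[Y]\le2Tn^{10}Y^*+Tn^6\,2^{n^2}\|h\|_\infty/J_{i+1}.$$
We may assume that generation $i$ has a state, and hence a core $(z,\emptyset)$. Then (5) and (6) show that the last term is at most $\mathbb E[Y]/2$.

Since $\|h\|_*\ge\gamma^{i+1}Y^*/n^4$, the cores of generation $i$ have total mass at most $2^{12}Tn^{14}\|h\|_*$. Summing over the $K^2\le n$ generations proves the lemma. ∎

We now replace the oracle by a simulator that sees only a few cores. Let $V_t$ be the span of $1$ and the queries of rounds $1,\dots,t$, and let $V_0=\{0\}$. We may give the sampler the restriction of $\nu$ to $V_t$, since this determines its answers. In round $t$, cores and masses refer to the list of all queries so far. Put
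$$\eta=(nT)^{-6},\qquad \rho=(nT)^{40},\qquad N=(nT)^{62}\le2^{L/16}.$$

> **Algorithm 1: Simulating round $t$.**
>
> 1. Set $\|h\|_\circ\leftarrow2^{n^2+1}|h|_2$ on $V_t$.
> 2. Repeat the following *probe* $n^3$ times.
>    - Choose a $\|\cdot\|_\circ$-orthonormal basis $h_1,h_2,\dots$ of $V_t$.
>    - Visit the cores in a fixed order of their possible descriptions. Report $(z,S)$ a Poisson number $n_{z,S}$ of times, with mean $\lambda_{z,S}=\rho\sum_iM_{z,S}(h_i)$.
>    - Set $(\hat{\mathsf A}h)_z\leftarrow\sum_{S\text{ reported}}(n_{z,S}/\lambda_{z,S})\,w_z\bar\Psi_{z,S}h(x_z)$.
>    - Set $\|h\|_\circ^2\leftarrow2|\hat{\mathsf A}h|_2^2+2\eta^2\|h\|_\circ^2$.
> 3. Return the functional $h\mapsto\langle\mathbf 1+\sigma g',\hat{\mathsf A}h\rangle$ on $V_t$. Here $g'$ is a standard Gaussian vector conditioned to reproduce the earlier answers.
>
> Abort if the total number of reports exceeds $N$, or if the final $\hat{\mathsf A}$ is not injective.

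The gradual refinement of the norm follows the chains of preconditioners used in spectral sparsification [14].

A report describes $S$ and the lineage of $z$ with its strings. We call the vertices, proposals and edges of a reported state *seen*. The root is always seen.

Fix the coins of the sampler and of Step 3. The *view* at any moment is the list of reports so far, together with the current position in the algorithm. It determines all queries, answers and rates.

**Lemma III.4.** *Let $\mathcal A$ be an event that requires at most $n^2$ unseen vertices and edges to be present, and requires $d$ unseen proposals to be on with prescribed parents and increments. Then $\mathbb P[\mathcal A\mid\mathrm{view}]\le2^{d+1}\mathbb P[\mathcal A]$.*

*Proof.* As a function of $G$, the likelihood of a view is proportional to
$$\mathbf 1[\text{all reported states exist}]\cdot\exp(-\text{total rate of the cores visited}).$$
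Removing an unseen vertex or edge, or switching off an unseen proposal, preserves the reported states and creates no core. It therefore cannot lower the likelihood.

Let $\mathcal A_0$ be the event that all objects named in $\mathcal A$ are absent or off. By independence, $\mathbb P[\mathcal A\mid\mathrm{view}]\le\mathbb P[\mathcal A]/\mathbb P[\mathcal A_0]$. Finally, $\mathbb P[\mathcal A_0]\ge2^{-d}(1-p)^{n^2}\ge2^{-d-1}$. ∎

An *accident* is an unseen edge that is present and has two seen endpoints. Given any view with at most $N$ reports, an accident exists with probability at most $4pN^2K^3\le2^{-2L}$. So, with probability at least $1-2^{-L}$, there is no accident after any report.

In that case, the previously seen vertices of each new report already form a clique of seen edges. Its new vertices have seen neighbors only within that report. By induction,

$(\ast)$ *every nonempty clique of seen vertices and edges lies inside one reported core.*

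In round $t$, call a core *large* if $|S|>tL$ or $|z|>2Kt$.

**Lemma III.5.** *Fix a view at the start of round $t\le R$ that satisfies $(\ast)$ and in which no earlier round reported a large core. With conditional probability at least $1-2^{-L/4}$, the large cores have total mass at most $2^{-L/2}M(h)$ for every $h\in V_t$.*

*Proof.* Call a state $(z_0,C)$ *known* if all of its vertices, proposals and edges are seen. Its *deficit* is $i=(t-1)L-|C|\in[0:K]$. By $(\ast)$, at most $4N^2K^{i+2}$ known states have deficit $i$.

Let $M^0$ be the total mass of the known states. This is a norm on $V_t$ determined by the view. Split a known state into its core $C_0$ and its light part $U$. By (3), (4) and lightness,
$$M_{z_0,C}\le(7K2^{-L})^{|U|}M_{z_0,C_0}.$$
There are at most $(NK)^s$ seen sets of size $s$, so $M^0\le2M$.

Call an unseen vertex $v$ a *giant* if, for some known $(z_0,C)$ with deficit $i$, the pair $(z_0,C\cup\{v\})$ is a state and
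$$y_v+\theta(|z_0|+|C|)>\theta(i+1).$$
The prior probability that $v$ extends this state is $2^Lu\kappa_v\,2^{-y_v-\theta(|z_0|+|C|)}$. By Lemma III.4, the expected number of giants is at most
$$\sum_{i\ge0}4N^2K^{i+2}\cdot2\cdot2^LKT\,p^{i+1}\le2^{-L}.$$

Suppose that there are no accidents and no giants, and take a core $(z,S)$. Let $z_0$ be the last seen proposal on the path from the root to $z$, and let $C$ be the seen part of $S$. Then $(z_0,C)$ is known.

Put $D=S\setminus C$, $s=|D|$ and $d=|z|-|z_0|$. For $v\in D$, the core condition and the absence of giants give
$$-\theta(d+s-1)\le y_v+\theta(|z_0|+|C|)\le\theta(i+1).$$
So the heights in $D$ lie in a half-open window of width $\theta(i+d+s+1)$.

We bound the expected mass of the cores that satisfy this window condition, for fixed $(z_0,C)$, $d$ and $s$. All of the additional objects are unseen, so Lemma III.4 applies.

- The prior probability of the new vertices and edges, multiplied by $W_z(S)/W_{z_0}(C)$, equals $u^s$.
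- The factor $2^d$ cancels the probability that the new proposals are on.
- Shares sum to $1$ in each generation. Summing over the new proposals thus contributes at most $\gamma^dw_{z_0}\mathcal P^d$.

By (2) and (3), the expected mass is at most
$$2\gamma^dw_{z_0}\,\mathcal P^{d+1}e^{2\beta(d+s)\bar P}\,\frac{\big(2\beta(i+d+s+1)\bar P\big)^s}{s!}\,|H_{z_0,C}|(x_{z_0}).$$
By (1) and $a^s/s!\le e^a$, this is at most
$$2e^{i+1}(8\gamma e^2)^d(6\beta e^2)^sM_{z_0,C}(h)\le6e^i2^{-d}8^{-s}M_{z_0,C}(h).$$

A large core has $s>i+L$ or $d>2K$. In each case, the coefficients sum to at most $2^{-L}$, because $i\le K$ and $K>4L$. The expected mass of the large cores, on the event that there are no accidents or giants, is thus at most $2^{1-L}M^0(h)$.

Sum this bound over an Auerbach basis for $M^0$ and apply Markov's inequality. Outside a further event of probability $4T2^{-L/2}$, the large cores have mass at most $2^{-L/2-1}M^0(h)\le2^{-L/2}M(h)$ for all $h$. ∎

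It remains to show that the simulation is accurate and that the sampler fails in it.

**The simulator learns $\mathsf A$.** Each report takes at most $n^6$ bits, so there are at most $\exp(2^{L/10})$ possible views at the start of a round. By a union bound, the conclusions of Lemma III.2 hold for all of the corresponding lists of queries, with probability $1-o(1)$. We now argue by induction on $t$.

Cores in generation $K^2$ are large, so Lemmas III.3 and III.5 give
$$M(h)\le Tn^{16}\|h\|_*\qquad(h\in V_t).\tag{7}$$
By (5), $\|h\|_*\le\|h\|_\circ$ at the first probe. Whenever this inequality holds, a probe has total rate at most $\rho(nT)^{16}$. The total rate of its large cores is at most $2^{-L/2}\rho(nT)^{16}$.

Condition on $G$ and the past. By (a), the contribution of a core to $\hat{\mathsf A}h_i$ has variance at most $9M_{z,S}(h_i)/\rho$ and bias at most $2^{-L/5}M_{z,S}(h_i)$. These contributions are independent. By (7) and Chebyshev's inequality, with probability $1-O((nT)^{-12})$,
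$$|(\hat{\mathsf A}-\mathsf A)h|_2\le\eta\|h\|_\circ,\qquad|\langle\mathbf 1,(\hat{\mathsf A}-\mathsf A)h\rangle|\le\eta\|h\|_\circ\qquad(h\in V_t).\tag{8}$$
The updated squared norm then lies between $\|h\|_*^2$ and $4\|h\|_*^2+6\eta^2\|h\|_\circ^2$. Initially, $\|h\|_\circ\le2^{2n^2}\|h\|_*$ by (5) and (7). Hence $\|h\|_\circ\le3\|h\|_*$ at the last probe.

There are at most $n^4$ probes in all. Summing the failure probabilities, we find that with probability $1-o(1)$ the simulation does not abort, has no accident and reports no large core. Moreover, every round ends with (8) holding with $3\eta\|h\|_*$ on the right.

**The simulator imitates the oracle.** Run the probes alongside the true oracle as well, without showing them to the sampler. Given $G$ and the past, the true answers in round $t$ have the law of Step 3 with $\mathsf A$ in place of $\hat{\mathsf A}$.

Choose a basis of $V_t$ that is orthonormal for $\sigma\|\cdot\|_*$ and begins with a basis of $V_{t-1}$. Before conditioning on the earlier answers, the two laws are $\mathcal N(a,I)$ and $\mathcal N(a+a',I+E)$, with $|a'|_2\le3\eta/\sigma$ and $\|E\|_{\mathrm{op}}\le7\eta$.

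In the true process, the answers reveal at most $T$ adaptively chosen orthogonal components of $g$. Their squared length has mean at most $T$. Except with probability $1/n$, the earlier answers are therefore within $\sqrt{nT}$ of their mean in every round.

On this event, the two conditional means differ by $O(\eta/\sigma+\eta\sqrt{nT})$. The conditional covariances differ by $O(\eta\sqrt T)$ in Frobenius norm. By Pinsker's inequality, the conditional laws are within $O(n^{-3})$ in total variation. Coupling the two processes round by round shows that the joint laws of $G$ and the output are within $o(1)$.

**The sampler fails.** In the simulation, the output $x$ is determined by the coins and the view. By Lemma III.4, the probability that an unseen present vertex has a label agreeing with $x$ is at most $2K\Lambda2^{2\Lambda-m}=o(1)$.

By $(\ast)$ and the absence of accidents, cliques of seen vertices have size at most $RL<K/4$. Thus $\mathbb P[x\in\mathcal E]=o(1)$ in the simulation, and hence also with the true oracle. Together with Lemma III.1, this proves the theorem. ∎

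## IV. Sampling with Exact Scores

In this section, we apply Theorem III.1 to diffusion models. For $X\sim\mu$ and an independent standard Gaussian vector $\zeta$, the denoiser is
$$D(y,t)=\mathbb E[X\mid X+\sqrt t\,\zeta=y].$$
The score of $\mu*\mathcal N(0,tI)$ at $y$ is $(D(y,t)-y)/t$, so the two oracles are equivalent. The sampler may query any $y\in\mathbb R^n$ and any $t>0$.

**Theorem IV.1.** *Let $0\le\tau\le1/(4\ln n)$. Suppose that a sampler makes at most $T$ exact score queries in expectation and, for every $\mu$ on $\{\pm1\}^n$, has output law within total variation distance $1/2$ of $\mu*\mathcal N(0,\tau I)$. Then, for some $\mu$, its expected number of rounds is $\Omega(\sqrt n/\log^2(nT))$.*

*Proof.* Let $f(x)=\prod_j\exp(y_jx_j/t)$. Since $|x|_2$ is constant on the cube, $D(y,t)_j=\mu(x_jf)/\mu(f)$. So $n+1$ product queries answer one score query.

Stop the sampler when it exceeds eight times its worst-case expected number of rounds or queries. This changes its output law by at most $1/4$. Taking coordinatewise signs recovers $X$ from $X+\sqrt\tau\,\zeta$ with probability at least $1-1/n$.

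We obtain a sampler for every $\mu$ with error at most $3/4+1/n$, and Theorem III.1 applies. ∎

*Tightness:* Suppose that $\mu$ is supported within distance $r$ of its mean. Anari et al. [2] sample within total variation distance $\epsilon$ of $\mu*\mathcal N(0,\tau I)$ in
$$O\big(\sqrt n\,\mathrm{polylog}(r,n,1/\tau,1/\epsilon)\big)$$
expected rounds. Their sampler makes polynomially many denoiser queries when these parameters are polynomial. On the cube, $r\le2\sqrt n$. For polynomially many queries and inverse-polynomial $\tau$, the optimal number of rounds is therefore $\tilde\Theta(\sqrt n)$.

*Other oracles:* A weighted count, as used in [5], is a product query. Likewise, if each bit passes independently through any channel, every posterior marginal is a ratio of two product queries. Thus, no coordinatewise noising process allows a discrete diffusion model to beat the bound. The bound also survives access to the exact density of $\mu*\mathcal N(0,tI)$ and its derivatives of any fixed order, since each of these is a product query.

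## V. Discussion and Future Work

We showed that parallel sampling with exact scores takes $\tilde\Theta(\sqrt n)$ rounds in the worst case. Slicing by level sets places noise at the scale of every query, and the nested generations of proposals renew this noise as the sampler learns. As a result, an exact oracle reveals little more than a polynomial number of cliques, whose size grows slowly from round to round.

Several questions remain. First, our lower bound and the upper bound of [2] differ by logarithmic factors, and we do not know the right dependence on $T$. Second, our instance has an exponentially long description, and it would be interesting to find one whose score can be evaluated efficiently. Finally, the result does not limit samplers for structured families such as planar perfect matchings, for which we ask whether weighted counts allow polylogarithmically many rounds.

## Appendix A: A Moment Bound for Cliques

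The following estimate is in the spirit of Kim and Vu [15]. Consider a graph whose vertices and edges are present independently. Let $\pi(U)$ be the probability that $U$ is a clique, and let $\chi(U)=\mathbf 1[U\text{ is a clique}]/\pi(U)$.

**Lemma A.1.** *Let $X=\sum_{|U|\le K}c(U)\chi(U)$. Suppose that for every $I$, including $I=\emptyset$,*
$$\sum_{U\supseteq I}|c(U)|\le A\,\epsilon^{|I|}\pi(I).$$
*If $q\ge2$ is even and $qK\epsilon\le1/2$, then $\|X-\mathbb EX\|_q\le12A\sqrt{qK\epsilon}$.*

*Proof.* Expand the $q$th central moment over tuples $(U_1,\dots,U_q)$. A term vanishes if some $U_i$ is disjoint from all of the others.

Multiplying a product of $\chi$'s by another $\chi$ never lowers its mean. Hence
$$\Big|\mathbb E\prod_i(\chi(U_i)-1)\Big|\le2^q\,\mathbb E\prod_i\chi(U_i)\le2^q\prod_i\pi(I_i)^{-1},\qquad I_i=U_i\cap\bigcup_{i'<i}U_{i'}.$$
In a nonvanishing term, every set meets an earlier or a later one. At the cost of a factor $2$ for reversing the order, we may assume that at least $q/2$ of the $I_i$ are nonempty. There are at most $2^q$ ways to choose $q/2$ such positions.

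Sum over $U_q,\dots,U_1$ in turn, and put $\epsilon'=(1+\epsilon)^{qK}-1\le2qK\epsilon\le1$. A chosen position contributes at most $A\epsilon'$, and any other position at most $2A$. The moment is thus at most $2\cdot4^qA^q(2\epsilon')^{q/2}$. ∎

## Appendix B: Proof of Lemma III.2

Let $q=2^{L/4}$. Fix $(z,S)$, condition on its being a state, and put $j=|z|+|S|$.

The *link* of the state consists of the present vertices that are joined to $S$ and to the lineage of $z$. A vertex in a block not used by $S$ lies in the link independently with probability $2^{\ell-m}p^j$. Let $\pi$ and $\chi$ refer to the link. The definitions give
$$\prod_{v\in I}2^Lu\kappa_v=\pi(I)\,2^{F_z(S\cup I)-F_z(S)}.\tag{9}$$

*Counting cores:* The count in (c) equals $\sum_D\pi(D)\chi(D)$, summed over the sets $D$ of size $s$ for which $S\cup D$ satisfies the core inequalities. For $I\subseteq D$, these inequalities and (9) give
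$$\pi(D)\le\pi(I)\prod_{v\in D\setminus I}2^Lu\kappa_v.$$
So Lemma A.1 applies with $A=(2^LKT)^s$ and $\epsilon=2^{-L}$, and the count has $L^q$ norm at most $2A$. For $s\ge1$, it exceeds $2^{3Ls/2}$ with probability at most $e^{-q}$. The case $s=0$ is trivial.

*Averaging by scales:* Fix $h\in V$ and a string $x$, and write $H=H_{z,S}$. Let $\mathcal V_r$ consist of the vertices, in blocks not used by $S$, with $-\theta r\le y_v+\theta j<0$. Define
$$c_r(U)=u^{|U|}W_z(S)\,h_{S\cup U}^{j+r}(x),\qquad X_r=\sum_{U\subseteq\mathcal V_r\text{ light}}c_r(U)\chi(U).$$
Every member of a light set has $y_v+\theta j<0$, so $X_r=\Psi_{z,S}h(x)$ for all large $r$. Define $X_r^\xi$ by inserting the factor $\xi^U$.

We control these sums by
$$\Gamma(U)=(4u)^{|U|}\,\mathcal P\prod_{v\in U}(\delta_v+P_v)|H|(x),\qquad\Gamma_0=\Gamma(\emptyset)=\mathcal P|H|(x).$$
Estimates (1)–(4) give
$$|c_{2r}(U)|\le2e^{12\beta r}4^{-|U|}\Gamma(U),\qquad\sum_{I\subseteq U\subseteq\mathcal V_{2r}}\Gamma(U)\le e^{48\beta r}\Gamma(I),\tag{10}$$
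$$\Gamma(U\cup I)\le\Gamma(U)\prod_{v\in I}24Ku\kappa_v\qquad(U\cap I=\emptyset).\tag{11}$$

Let $\Theta_r=\sum_{U\subseteq\mathcal V_{2r}\text{ light}}\Gamma(U)\chi(U)$. Subsets of light sets are light. By (9)–(11), Lemma A.1 therefore applies to $\Theta_r$ with $A=e^{48\beta r}\Gamma_0$ and $\epsilon=24K2^{-L}$. It applies to $X_{2r}$ with the same $\epsilon$ and $A=2e^{60\beta r}\Gamma_0$. In both cases, $12\sqrt{qK\epsilon}\le2^{-L/4}$. In particular, $\|\Theta_r\|_q\le2e^{48\beta r}\Gamma_0$.

We claim that, for $r\ge L$,
$$\|X_{2r}-X_r\|_q\le2^{-r/2}\Gamma_0,\qquad\big\|\mathbb E_\xi|X_{2r}^\xi-X_r^\xi|\big\|_q\le2^{-r/2}\Gamma_0.\tag{12}$$

Split $U\subseteq\mathcal V_{2r}$ into $U_1=U\cap\mathcal V_r$ and $U_2=U\setminus U_1$. Write $\chi(U)=\chi(U_1)\chi'(U_2)$, where $\chi'$ and $\pi'$ refer to the part of the link joined to $U_1$. Expanding $B_{b,j+r}-B_{b,j+2r}$ as a sum over vertices shows that
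$$X_r=\sum_{U\subseteq\mathcal V_{2r}:\ U_1\text{ light}}c_{2r}(U)\chi(U_1).$$
We treat two ranges of $|U|$.

**Case 1: $|U|>r/2$.** By (10), these terms have total absolute value at most $2e^{60\beta r}2^{-r}\Theta_r$ in each of $X_r$ and $X_{2r}$.

**Case 2: $|U|\le r/2$.** Adding a vertex of $U_2$ to any subset of $S\cup U$ that omits it lowers $F_z$. Hence $U$ is light exactly when $U_1$ is. These terms contribute
$$\sum_{U_1\text{ light}}\chi(U_1)\sum_{|U_2|\le r/2-|U_1|}c_{2r}(U_1\cup U_2)\,(\chi'(U_2)-1)$$
to the difference. The inner sum is independent of the link restricted to $\mathcal V_r$.

For $I\subseteq U_2$, every $v\in I$ has $y_v+\theta j<-\theta r$. Together with $|U|\le r/2$ and (9), this gives
$$\prod_{v\in I}2^Lu\kappa_v\le\pi'(I)\,p^{|I|}\,2^{-\theta r|I|/2}.\tag{13}$$
So Lemma A.1 applies to the inner sum with $A=2e^{60\beta r}\Gamma(U_1)$ and $\epsilon=24K2^{-L-\theta r/2}$. By Minkowski's inequality, the whole contribution has conditional $L^q$ norm at most $2e^{60\beta r}2^{-r}\Theta_r$.

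Adding the two cases gives $\|X_{2r}-X_r\|_q\le12e^{108\beta r}2^{-r}\Gamma_0$, which proves the first part of (12).

For the second part, the factors $\xi$ have mean $1$ in Case 1. In Case 2, $\xi^{U_1}$ has mean $1$ and is independent of the inner sum. In that sum, we treat $\xi$ as an additional thinning of the vertices. This replaces $\pi'(I)$ by $\pi'(I)p^{|I|}$, which (13) allows. Jensen's inequality then gives the same bound.

*The first scale:* Define $\bar\Psi_{z,S}h(x)=\mathbb E[X_L]$. Taking $2r=L$ in (10), and using $\beta L=10^{-6}$,
$$|\mathbb EX_L|\le3\Gamma_0,\qquad\|X_L-\mathbb EX_L\|_q\le3\cdot2^{-L/4}\Gamma_0.$$
The product expansion that proves (3) also gives $|c_L(\emptyset)-H(x)|\le2(e^{6\beta L}-1)\Gamma_0$. Hence
$$\mathbb E_\xi|X_L^\xi-H(x)|\le2(e^{6\beta L}-1)\Gamma_0+2e^{6\beta L}(\Theta_{L/2}-\Gamma_0).$$
Here $\Gamma_0\le\mathbb E[\Theta_{L/2}]\le e^{24\beta L}\Gamma_0$. By Lemma A.1, the right-hand side has $L^q$ norm at most $10^{-4}\Gamma_0$.

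Summing (12) over $r=L,2L,4L,\dots$ now yields
$$\|\Psi_{z,S}h(x)-\bar\Psi_{z,S}h(x)\|_q\le4\cdot2^{-L/4}\Gamma_0,\qquad\big\|\mathbb E_\xi|\Psi_{z,S}^\xi h(x)-H(x)|\big\|_q\le10^{-3}\Gamma_0.$$

*Uniformity:* Each of these two quantities exceeds $e$ times its bound with probability at most $e^{-q}$. Their absolute values are seminorms in $h$, and they vanish when $\Gamma_0=0$, since then $H\equiv0$.

It thus suffices to control them on a $1/2$-net of the unit sphere of the seminorm $\Gamma_0$. The net has at most $5^T$ points and costs a factor $2$, which leaves the bounds in (a) and (b) intact.

The number of choices of $z$, $S$, $x$, $s$ and a net point is at most $e^{q/2}/3$. The total failure probability is at most $e^{-q/2}\le\exp(-2^{L/5})$. ∎
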